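\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wh}{\widehat}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }

\title{Contact squeezing at all scales: cylinders versus balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eliashberg, Kim and Polterovich proved that in $\R^{2n}\times S^1$ a prequantized ball of capacity $R_1$ cannot be squeezed into a prequantized cylinder of capacity $R_2\le R_1$ if $[R_2,R_1]$ contains an integer. What happens between consecutive positive integers? When the target is a ball, rigidity persists by the work of Chiu and Fraser. We show that for the cylinder, and even for the polydisc, the answer is the opposite one: if $n\ge2$, a squeezing exists whenever $[R_2,R_1]$ contains no integer. We also prove that the prequantization of a bounded convex domain can be squeezed into itself exactly when its Ekeland--Hofer--Zehnder capacity is less than $1$, and we find the exact amount of room needed to squeeze a ball or an ellipsoid. The squeezings come from a contact flow attached to a closed characteristic.
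\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Contact (non)-squeezing}

Let $z=p+iq$ be the coordinate on $\R^{2n}=\C^n$. Put $\alpha=\frac12(p\,dq-q\,dp)$, $\omega=d\alpha$, $\rho_j=\pi|z_j|^2$ and $\rho=\rho_1+\dots+\rho_n$. The ball, the cylinder and the polydisc of capacity $R$ are
\[
B(R)=\{\rho<R\},\qquad C(R)=\{\rho_1<R\},\qquad P(R)=\{\rho_1,\dots,\rho_n<R\}.
\]
We work in $V=\R^{2n}\times S^1$, $S^1=\R/\Z$, with the contact form $\lambda=dt-\alpha$. We write $\wh U=U\times S^1$ for $U\subset\R^{2n}$, and $\cG$ for the group of compactly supported contactomorphisms of $V$. A bounded set $A\subset V$ \emph{can be squeezed} into $A'$ \emph{inside} an open set $W$ if some contact isotopy, which starts at the identity and is compactly supported in $W$, takes the closure of $A$ into $A'$. When $W=V$ we do not mention it.

Eliashberg, Kim and Polterovich \cite[Theorems 1.2 and 1.3]{EKP} proved the following two statements.
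\begin{itemize}
\item[(NS)] If $R_2\le m\le R_1$ for a positive integer $m$, then no element of $\cG$ takes the closure of $\wh B(R_1)$ into $\wh C(R_2)$.
\item[(S)] If $n\ge2$ and $R_1<1$, then $\wh B(R_1)$ can be squeezed into every $\wh B(R_2)$.
\end{itemize}
They left open the range $1\le m<R_2<R_1<m+1$, both for the target $\wh B(R_2)$ and for the target $\wh C(R_2)$. For the ball, Chiu \cite{Chiu} and Fraser \cite{F} showed that there is no squeezing in this range; another proof is given in \cite{FSZ}. For the cylinder, (NS) has been reproved by other methods, see for instance \cite{AM}, but to our knowledge the remaining range has stayed open (cf.\ the survey \cite{U}). Our main result settles it.

\begin{thm}[Squeezing at large scale]\label{thm-main}
Let $n\ge2$ and $R_1,R_2>0$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $R_2>\lfloor R_1\rfloor$;
\item[(ii)] $\wh B(R_1)$ can be squeezed into $\wh P(R_2)$;
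\item[(iii)] $\wh B(R_1)$ can be squeezed into $\wh C(R_2)$.
\end{itemize}
If they hold and $R_1\ge1$, the squeezing can be performed inside $\wh B(\lfloor R_1\rfloor+1)$.
\end{thm}

Thus the integer in (NS) is indispensable at every scale. For instance, $\wh B(1.99)$ can be squeezed into $\wh C(1.01)$, although it cannot be squeezed into $\wh B(1.98)$. Here (ii)$\Rightarrow$(iii) is trivial and (iii)$\Rightarrow$(i) is (NS). The new implication is (i)$\Rightarrow$(ii) for $R_1\ge1$. It fails for $n=1$ by \cite{E}.

\subsection{Negligible domains and symplectic capacities}

Our construction also locates the transition from squeezing to non-squeezing for every convex domain. Denote by $c(U)$ the Ekeland--Hofer--Zehnder capacity of a bounded convex domain $U\subset\R^{2n}$. If $\p U$ is smooth, this is the minimal action $\int_x\alpha$ of a closed characteristic $x$ of $\p U$. It is monotone under inclusions, satisfies $c(aU)=a^2c(U)$, and extends by continuity to non-smooth convex domains \cite{HZ}.

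\begin{thm}\label{thm-convex}
Let $n\ge2$ and let $U\subset\R^{2n}$ be a bounded convex domain. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $c(U)<1$;
\item[(ii)] $\wh U$ can be squeezed into $\wh B(r)$ for every $r>0$;
\item[(iii)] some element of $\cG$ takes the closure of $\wh U$ into $\wh U$.
\end{itemize}
\end{thm}

Following \cite{EKP}, call an open subset of $V$ \emph{negligible} if each of its compact subsets can be squeezed into every $\wh B(r)$. The \emph{contact squeezing number} $sq(U)$ is the infimum of those $b>0$ for which $\wh{b^{-1/2}U}$ is negligible. By \cite[Theorem 1.7]{EKP} it lies between the capacities defined by inscribed balls and by circumscribed cylinders. Theorem \ref{thm-convex} computes it.

\begin{cor}
For $n\ge2$, $sq(U)=c(U)$ for every bounded convex domain $U\subset\R^{2n}$.
\end{cor}

Parts of Theorem \ref{thm-convex} were known. The implication (i)$\Rightarrow$(ii) follows from the negligibility of $\wh C(1)$ \cite[Theorem 1.6]{EKP} whenever $c(U)$ equals the cylindrical capacity of $U$. This equality holds in dimension four by Abbondandolo, Edtmair and Kang \cite{AEK}. The inequality $sq\ge c$ can be derived from Sandon's contact capacity \cite{S}. For convex toric domains, the obstruction to (iii) is contained in the computations of Zhang \cite{Z}.

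\subsection{Room for squeezing}

The construction of \cite{EKP} squeezes $\wh B(R)$, $R<1$, inside $\wh B(R')$ when $1/R-1/R'>1$. Restrictions on $R'$ were found in \cite[Theorem 1.5]{EKP}, where they are shown to be sharp if $1/R$ is an integer, and were strengthened in \cite{F}. We give the complete answer, which extends to the ellipsoids $E(\mathbf R)=\{\sum_j\rho_j/R_j<1\}$.

\begin{thm}\label{thm-room}
Let $n\ge2$ and $0<R_j<R_j'\le\infty$ for $j=1,\dots,n$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $R_j<1/N<R_j'$ for some $j$ and some positive integer $N$;
\item[(ii)] $\wh E(\mathbf R)$ can be squeezed into every $\wh B(r)$ inside $\wh E(\mathbf R')$;
\item[(iii)] $\wh E(\mathbf R)$ can be squeezed into itself inside $\wh E(\mathbf R')$.
\end{itemize}
\end{thm}

In particular, $\wh B(1+\e)$ provides enough room for squeezing all the domains $\wh B(R)$ with $R<1$. The room required in \cite{EKP} tends to infinity as $R\to1$.

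\subsection{Squeezing versus closed characteristics}\label{subsec-versus}

Theorems \ref{thm-convex} and \ref{thm-room} follow from the next two results. Closed characteristics are allowed to be multiply covered, and are oriented so that their action is positive.

\begin{thm}[Squeezing]\label{thm-sq}
Let $n\ge2$, and let $D\ni0$ be a bounded convex domain whose boundary is smooth and carries a closed characteristic of action $1$. Then $\wh D$ is negligible. If $D=E(\mathbf R)$, the squeezings can be performed inside $\wh W$ for any open set $W\supset\overline D$.
\end{thm}

By a \emph{starshaped domain} we mean a set $\{H<1\}$, where $H$ is smooth and positive on $\R^{2n}\setminus\{0\}$ and homogeneous of degree $2$.

\begin{thm}[Non-Squeezing]\label{thm-nonsq}
Let $U\subset\R^{2n}$ be a starshaped domain. If all closed characteristics of $\p U$ have action greater than $1$, then no element of $\cG$ takes the closure of $\wh U$ into $\wh U$.
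\end{thm}

This extends the theorem of Chiu and Fraser from balls to starshaped domains.

\begin{proof}[Theorems \ref{thm-sq} and \ref{thm-nonsq} $\Rightarrow$ Theorem \ref{thm-convex}]
Compactly supported Hamiltonian isotopies of $\R^{2n}$ lift to compactly supported contact isotopies of $V$. Hence we may translate $U$ and assume that $0\in U$. Then (ii)$\Rightarrow$(iii) is clear.

If $c(U)<1$, choose a smooth convex domain of capacity less than $1$ containing $\overline U$, and dilate it to a domain $D$ with $c(D)=1$. Theorem \ref{thm-sq} gives (ii).

Suppose that $c(U)\ge1$ and that $\Phi\in\cG$ is as in (iii). Choose a smooth convex domain $U'\supset\overline U$ so close to $U$ that $\Phi$ takes the closure of $\wh{U'}$ into $\wh U$. Then $c(U')>1$, which contradicts Theorem \ref{thm-nonsq}.
\end{proof}

We shall twice use a version of the twist from \cite[Propositions 1.24 and 2.1]{EKP}. For $\theta\in[0,\infty)^n$ put $H_\theta=\sum_j\theta_j\rho_j$, and consider the diffeomorphism
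\begin{equation}\label{eq-twist}
T_\theta\colon\{H_\theta<1\}\times\R\to\C^n\times\R,\qquad
T_\theta(z,t)=\Big(\frac{(e^{-2\pi i\theta_1t}z_1,\dots,e^{-2\pi i\theta_nt}z_n)}{\sqrt{1-H_\theta(z)}},\,t\Big).
\end{equation}
We have $T_\theta^*\alpha=(\alpha-H_\theta\,dt)/(1-H_\theta)$. Therefore $T_\theta^*\lambda=\lambda/(1-H_\theta)$, and $T_\theta$ is a contactomorphism.

\begin{proof}[Theorems \ref{thm-sq} and \ref{thm-convex} $\Rightarrow$ Theorem \ref{thm-room}]
Assume (i). Choose numbers $R_l''\in(R_l,R_l')$, $l=1,\dots,n$, with $R_j''=1/N$. The circle $\{\rho_j=1/N\}$ in the $z_j$-axis, traversed $N$ times, is a closed characteristic of $\p E(\mathbf R'')$ of action $1$. Theorem \ref{thm-sq} gives (ii), and (ii) implies (iii).

Suppose that (i) fails. Put $a_j=1/R_j$ and $\theta_j=\lfloor1/R_j'\rfloor$, so that $0<a_j-\theta_j\le1$ for all $j$. Since $\theta\in\Z^n$, the map $T_\theta$ descends to a contactomorphism onto $V$ from the domain $\{H_\theta<1\}\times S^1$, which contains $\wh E(\mathbf R')$. It takes $\wh E(\mathbf R)$ to $\wh U$, where $U=\{H_{a-\theta}<1\}$ is an ellipsoid with $c(U)\ge1$. Conjugating a squeezing as in (iii) by $T_\theta$, we get a contradiction with Theorem \ref{thm-convex}.
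\end{proof}

\subsection{A guide for the reader}

The source of all our squeezings is Contraction Lemma \ref{lem-contr}. In Section \ref{sec-tool} we prove it and deduce Theorem \ref{thm-sq}. In Section \ref{sec-large} we apply it in dimension $2n-1$ to prove Theorem \ref{thm-main}. Section \ref{sec-nonsq}, which is independent of Sections \ref{sec-tool} and \ref{sec-large}, contains the proof of Theorem \ref{thm-nonsq}. Section \ref{sec-disc} lists some questions that we do not answer.

\section{Closed characteristics as a squeezing tool}\label{sec-tool}

\subsection{The Contraction Lemma}

In this subsection $n\ge1$. Let $D\ni0$ be a bounded convex domain with smooth boundary. Let $x\colon S^1\to\p D$ be a closed characteristic of action $1$, parameterized so that $\alpha(\dot x)=\frac12\omega(x,\dot x)\equiv1$. Then
\[
\Gamma=\{(-x(t),t):t\in S^1\}\subset V
\]
is an embedded isotropic circle.

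\begin{lemma}[Contraction Lemma]\label{lem-contr}
Let $A\subset\wh D$ be compact and let $O$ be a neighborhood of $\Gamma$. There is a compactly supported contact flow $\psi_s$ on $V$, $\psi_s^*\lambda=\gamma_s\lambda$, such that
\begin{itemize}
\item[(i)] $\psi_s(A)\subset O$ for all sufficiently large $s$;
\item[(ii)] $\gamma_s\to0$ uniformly on $A$ as $s\to+\infty$.
\end{itemize}
If $D=E(\mathbf R)$, the support can be chosen in any given neighborhood of $\overline D\times S^1$.
\end{lemma}

\begin{proof}
Define two functions on $V$ by
\[
\kappa(z,t)=\tfrac12\,\omega(z,x(t)),\qquad \ell(z,t)=\p_t\kappa=\tfrac12\,\omega(z,\dot x(t)).
\]
For fixed $t$ the function $\ell$ is linear in $z$, equals $1$ at $x(t)$, and has kernel $T_{x(t)}\p D$. By convexity, $\wh D\subset\{\ell<1\}$.

\step{1} Consider the vector field
\[
Z=-x(t)+\ell(z,t)\,z,
\]
which is tangent to the fibers $\R^{2n}\times\{t\}$. Put $w=z-\ell x$. Along $Z$ we have
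\[
Z\ell=\ell^2-1,\qquad Zw=\ell\,w .
\]
Hence every trajectory of $Z$ in $\{\ell<1\}$ exists for all positive times and converges to a point of $\Gamma=\{\ell=-1,\ w=0\}$.

Put $\nu=(\ell+1)^2+|w|^2$, and choose $\e\in(0,1/2)$ so that the compact tube $T=\{\nu\le\e^2\}$ lies in $O$. On $T$ we have $\ell\le-1/2$, and so
\[
Z\nu=2(\ell-1)(\ell+1)^2+2\ell|w|^2\le-\nu .
\]
Since $A$ is compact, there is $\tau_0>0$ such that the time-$\tau_0$ map of $Z$ takes $A$ into the interior of $T$.

\step{2} We approximate the direction of $Z$ by that of a contact vector field. The contact Hamiltonian $K$ generates the field $X=v+a\,\p_t$ given by
\[
\omega(v,\cdot)=d_zK+\tfrac12K_t\,\omega(z,\cdot),\qquad a=K+\tfrac12\omega(z,v),
\]
and $L_X\lambda=K_t\lambda$. For $K=\phi(\kappa)$ this gives
\[
X=\tfrac12\phi'(\kappa)\,Z+\big(\phi(\kappa)-\tfrac12\kappa\phi'(\kappa)\big)\p_t,\qquad L_X\lambda=\phi'(\kappa)\,\ell\,\lambda .
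\]
Take $\phi(\kappa)=\kappa\sqrt{\kappa^2+\delta^2}$ with $\delta>0$. Then $\phi'=(2\kappa^2+\delta^2)/\sqrt{\kappa^2+\delta^2}\ge\delta$, and
\[
X=\tfrac12\phi'(\kappa)\,Z_\delta,\qquad\text{where}\quad Z_\delta=Z+\frac{\kappa\delta^2}{2\kappa^2+\delta^2}\,\p_t .
\]
The coefficient of $\p_t$ in $Z_\delta$ is at most $\delta$ in absolute value. Fix $\delta$ so small that the time-$\tau_0$ map of $Z_\delta$ is defined on $A$ and takes it into $T$, and that $Z_\delta\nu<0$ on $\p T$. Then the closure $A'$ of the union of all forward $Z_\delta$-trajectories starting in $A$ is compact.

\step{3} Cut off $K$ outside a neighborhood of $A'$, and let $\psi_s$ be the resulting contact flow. Its trajectories starting in $A$ are those of $Z_\delta$, traversed with speed at least $\delta/2$. They lie in $T$ for $s\ge2\tau_0/\delta$, which proves (i). For these $s$,
\[
\frac d{ds}\log\gamma_s=(\phi'(\kappa)\,\ell)\circ\psi_s\le-\frac\delta2\quad\text{on }A,
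\]
which proves (ii).

Finally, let $D=\{H<1\}$ with $H$ a quadratic form. Then $2\ell=dH_x(z)=dH_z(x)$, and so $Z_\delta H=2\ell(H-1)$. Thus $A'\subset\overline D\times S^1$, and the cut-off can be made in any neighborhood of this set.
\end{proof}

For the ball $B(1)$, the field $Z$ on each fiber generates hyperbolic automorphisms in the projective model of real hyperbolic space. Dilations of a similar kind appear in \cite[Appendix B]{EKP}. Contact flows contracting the complement of a skeleton are used by Courte and Massot \cite{CM} and by Hedicke and Shelukhin \cite{HS}.

\subsection{Moving the isotropic circle}

The next lemma is an instance of Gromov's $h$-principle for subcritical isotropic embeddings. We include a direct proof.

\begin{lemma}\label{lem-circle}
Let $n\ge2$ and $r>0$. Let $y\colon S^1\to\C^n$ be a loop with $\alpha(\dot y)\equiv1$, and let $W$ be an open set containing $\{ay(t):0\le a\le1,\ t\in S^1\}$. Then the graph of $y$ can be squeezed into $\wh B(r)$ inside $\wh W$.
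\end{lemma}

\begin{proof}
The loop $y$ avoids the origin. Since $n\ge2$, there is a smooth loop $v(t)$ which is Hermitian orthogonal to $y(t)$ and satisfies $\pi|v|^2\equiv1$. For a large integer $N$ put
\[
u(t)=N^{-1/2}e^{2\pi iNt}v(t),\qquad y_s=(\cos s)\,y+(\sin s)\,u,\qquad s\in[0,\pi/2].
\]
We have $\dot u=2\pi iNu+O(N^{-1/2})$, $\omega(y,iu)=0$ and $\frac12\omega(u,2\pi iNu)=1$. Hence $\alpha(\dot y_s)=1+O(N^{-1/2})$.

The rescaled loops $\tilde y_s=y_s/\sqrt{\alpha(\dot y_s)}$ satisfy $\alpha(\dot{\tilde y}_s)\equiv1$, so their graphs are embedded isotropic circles. Moreover, $\tilde y_0=y$ and $\tilde y_s=(\cos s)\,y+O(N^{-1/2})$. For large $N$ all the graphs lie in $\wh W$, and the last one lies in $\wh B(r)$. An isotopy of closed isotropic submanifolds of $\wh W$ extends to a compactly supported contact isotopy of $\wh W$ \cite[Theorem 2.6.2]{Ge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sq}]
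Let $A\subset\wh D$ be compact and let $r>0$. Lemma \ref{lem-circle}, applied to $y=-x$, gives a contact isotopy which takes $\Gamma$, and hence some neighborhood $O$ of $\Gamma$, into $\wh B(r)$. Precede it by the flow from Lemma \ref{lem-contr}, which takes $A$ into $O$. If $D=E(\mathbf R)$, the cone over $-x$ lies in $\overline D$, and both isotopies can be supported in $\wh W$.
\end{proof}

\section{Squeezing at large scale}\label{sec-large}

Throughout this section $n\ge2$, and $k\ge2$ is an integer. The group $\Z_k$ acts on $\C^n$ by multiplication by the $k$-th roots of unity.

\subsection{Reduction to an equivariant problem}

Apply the twist \eqref{eq-twist} with $\theta=(1/k,\dots,1/k)$. It identifies $\wh B(k)$ with the quotient of $(\C^n\times\R,\ker\lambda)$ by the map
\[
(y,t)\mapsto(e^{-2\pi i/k}y,\,t+1).
\]
If $(y,t)=T_\theta(z,t)$, then $\rho_j(z)=\rho_j(y)/(1+\rho(y)/k)$. So for $R_1<k$ the domain $\wh B(R_1)$ corresponds to $B(R')\times\R$, where $R'=R_1/(1-R_1/k)$. The domain $\wh P(R_2)\cap\wh B(k)$ corresponds to $\Omega\times\R$, where
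\[
\Omega=\big\{y\in\C^n:\ \rho_j(y)<R_2\big(1+\rho(y)/k\big)\ \text{ for all }j\big\}.
\]

A compactly supported $\Z_k$-invariant Hamiltonian on $\C^n$ can be regarded as a contact Hamiltonian on $\C^n\times\R$. Its contact isotopy covers its Hamiltonian isotopy, and descends to a compactly supported contact isotopy of $\wh B(k)$. This proves the following.

\begin{lemma}\label{lem-red}
Suppose that an isotopy generated by a compactly supported $\Z_k$-invariant Hamiltonian on $\C^n$ takes the closure of $B(R')$ into $\Omega$. Then $\wh B(R_1)$ can be squeezed into $\wh P(R_2)$ inside $\wh B(k)$.
\end{lemma}

\begin{example}
Let $n=k=2$ and $R_2>1$. On the Lagrangian plane $L=\{y_2=\bar y_1\}$ we have $\rho_1=\rho_2=\rho/2$, so $\Omega$ contains all points sufficiently close to $L$, uniformly along $L$. A linear symplectic flow expanding $L$ and contracting $iL$ pushes any ball into this neighborhood, and its Hamiltonian is even. After a cut-off, we get a squeezing of $\wh B(R_1)$ into $\wh P(R_2)$ for all $R_1<2$ and $R_2>1$.
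\end{example}

For general $k$ we replace this linear flow by one that comes from the Contraction Lemma.

\subsection{Contracting caps of the sphere}

Equip the sphere $S=\{\rho=1\}$ with the contact form $\alpha$. Fix $\eta\in(0,1)$, and consider the subsets
\[
A_j=\{k\rho_j\ge k-1+\eta\},\qquad A_j^+=\{k\rho_j>k-1-\eta\}
\]
of $S$. Since $2k-2\ge k$, we have $A_i\cap A_j^+=\emptyset$ for $i\ne j$.

\begin{lemma}\label{lem-caps}
For every $\e>0$ there is a $\Z_k$-equivariant contact isotopy $\Psi_s$ of $S$, $s\in[0,1]$, with $\Psi_0=\mathrm{id}$ and $\Psi_1^*\alpha=\gamma\alpha$, where $0<\gamma<\e$ on $A_1\cup\dots\cup A_n$.
\end{lemma}

\begin{proof}
Denote by $B'(R)$ the ball of capacity $R$ in $\C^{n-1}$. The map
\[
\iota(u,t)=e^{-2\pi it/k}\left(\sqrt{\frac{1-\pi|u|^2/k}{\pi}}\,,\ \frac u{\sqrt k}\right)
\]
is a diffeomorphism from $B'(k)\times\R/k\Z$ onto $S\cap\{z_1\ne0\}$. It satisfies
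\[
\iota^*\alpha=-\frac1k\,(dt-\alpha),\qquad \iota(u,t+1)=e^{-2\pi i/k}\iota(u,t),\qquad k\rho_1\circ\iota=k-\pi|u|^2 .
\]
Thus $(S\cap\{z_1\neq0\})/\Z_k$ is identified with $B'(k)\times S^1$, and the contact forms agree up to a constant factor. The set $A_1$ corresponds to the closure of $B'(1-\eta)\times S^1$, and $A_1^+$ corresponds to $B'(1+\eta)\times S^1$.

Apply Lemma \ref{lem-contr} to the ball $D=B'(1)$. We get a $\Z_k$-equivariant contact flow $\psi^1_s$ of $S$, compactly supported in $A_1^+$, whose conformal factor tends to $0$ uniformly on $A_1$. Permuting the coordinates, we get such a flow $\psi^j_s$ for each $j$.

Choose $s_1,\dots,s_n$ successively, taking $s_j$ so large that the conformal factor of $\psi^1_{s_1}\circ\dots\circ\psi^j_{s_j}$ is less than $\e$ on $A_j$. The later flows are the identity near $A_j$, so they do not affect this bound. Put $\Psi_s=\psi^1_{ss_1}\circ\dots\circ\psi^n_{ss_n}$.
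\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

It remains to prove (i)$\Rightarrow$(ii) and the last assertion. For $R_1<1$ the implication follows from (S). Let $R_1\ge1$ and put $k=\lfloor R_1\rfloor+1$. Then $R_1<k$ and $R_2>k-1$. Choose $\eta\in(0,1)$ with $k-1+\eta\le R_2$, and take $\Psi_s$ from Lemma \ref{lem-caps} with $\e=R_2/R'$.

Write $\Psi_s^*\alpha=\gamma_s\alpha$, and lift $\Psi_s$ to $\C^n\setminus\{0\}$ by
\[
\widetilde\Psi_s(\sqrt a\,x)=\sqrt{a/\gamma_s(x)}\;\Psi_s(x),\qquad x\in S,\ a>0 .
\]
These maps preserve $\alpha$ and commute with $\Z_k$. So $g_s=\widetilde\Psi_s^{-1}$ is generated by a $\Z_k$-invariant Hamiltonian. Multiply this Hamiltonian by a function of $\rho$ which has compact support in $(0,\infty)$ and equals $1$ near $\bigcup_sg_s(\p B(R'))$. The new isotopy is compactly supported, and moves $\p B(R')$ as $g_s$ does. Hence it takes the closure of $B(R')$ onto the compact domain bounded by $g_1(\p B(R'))$, namely
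\[
Y=\{\sqrt a\,x:\ x\in S,\ 0\le a\le R'\gamma_1(x)\}.
\]
Take $y=\sqrt a\,x\in Y$ and an index $j$. If $x\in A_j$, then $\rho_j(y)\le a<R'\e=R_2$. If $x\notin A_j$, then
\[
\rho_j(y)\le\frac{k-1+\eta}k\,\rho(y)\le\frac{R_2}k\,\rho(y).
\]
In both cases $\rho_j(y)<R_2(1+\rho(y)/k)$. Thus $Y\subset\Omega$, and Lemma \ref{lem-red} completes the proof. \qed

\section{Non-squeezing of starshaped domains}\label{sec-nonsq}

Here we prove Theorem \ref{thm-nonsq}. The use of a cyclic symmetry of large prime order is due to Tamarkin and Chiu \cite{Chiu}, and was developed in \cite{F,FSZ,Z}. Our finite-dimensional model is close to the generating functions of \cite{Cha,S,FSZ}. In those proofs the equivariant groups are computed for the domain in question. We replace the computation by two general arguments: linking, as in \cite{HZ}, and uniform vanishing by displacement, as in \cite{Vi,GS}.

\subsection{Discrete loops}

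The substitution $t\mapsto t+\frac12p\cdot q$ preserves all domains $\wh U$, so in this section we may use the contact form $dt-p\,dq$. A Hamiltonian means a compactly supported smooth function $K$ on $V$. It generates the flow
\begin{equation}\label{eq-flow}
\dot q=-K_p,\qquad \dot p=K_q+pK_t,\qquad \dot t=K-p\cdot K_p .
\end{equation}
For a positive integer $k$, we call $K$ \emph{$k$-regular} if this flow has no closed trajectory $\R/k\Z\to V$ whose projection to $S^1$ has degree $k$. Paths of Hamiltonians are smooth and have supports in a common compact set.

Take a large integer $M$, and put $h=1/M$ and $N=kM$. Let $\cE_k$ be the manifold of sequences $(z_i,t_i)_{i\in\Z}$ in $\R^{2n}\times\R$ with
\[
z_{i+N}=z_i,\qquad t_{i+N}=t_i+k,
\]
considered up to adding the same integer to all $t_i$. Here $z_i=(p_i,q_i)$. The shift of the index by $M$ defines an action of $G=\Z_k$ on $\cE_k$. Put
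\[
R_i(t)=t+p_i\cdot(q_{i+1}-q_i)+hK(z_i,t),\qquad
X_k(K)=\{t_{i+1}>R_i(t_i)\ \text{for all }i\}\subset\cE_k .
\]
The set $X_k(K)$ is open and $G$-invariant, and it shrinks as $K$ increases. The fixed point set of the pair $(\cE_k,X_k(K))$ is $(\cE_1,X_1(K))$.

Fix a $t$-independent Hamiltonian $K_\infty$, and a coefficient field for cohomology. For $K\le K_\infty$ define a graded subspace of Borel equivariant cohomology by
\[
J_k(K)=\operatorname{Image}\Big(H^*_G\big(\cE_k,X_k(K)\big)\to H^*_G\big(\cE_k,X_k(K_\infty)\big)\Big).
\]
Clearly $K\le K'\le K_\infty$ implies $J_k(K)\subset J_k(K')$.

To describe the non-equivariant topology, put $\cL=(\R^{2n})^N$, with points $\mathbf z=(z_0,\dots,z_{N-1})$. For large $M$ each $R_i$ is an increasing diffeomorphism of $\R$ commuting with integer translations. Define
\[
F_K\colon\cL\times S^1\to\R,\qquad F_K(\mathbf z,t)=R_{N-1}\circ\dots\circ R_0(t)-t .
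\]
Forgetting $t_1,\dots,t_{N-1}$ maps $X_k(K)$ onto $\{F_K<k\}$. The forgotten coordinates range successively over the intervals
\[
R_{i-1}(t_{i-1})<t_i<(R_{N-1}\circ\dots\circ R_i)^{-1}(t_0+k).
\]
Thus $X_k(K)$ is a trivial bundle over $\{F_K<k\}$ with fiber $(0,1)^{N-1}$, and we get a homotopy equivalence
\begin{equation}\label{eq-reduce}
(\cE_k,X_k(K))\to(\cL\times S^1,\{F_K<k\}),
\end{equation}
compatible with inclusions. If $K$ does not depend on $t$, then neither does $F_K$. In that case we regard $F_K$ as a function on $\cL$:
\[
F_K=Q+h\sum_{i=0}^{N-1}K(z_i),\qquad Q=\sum_{i=0}^{N-1}p_i\cdot(q_{i+1}-q_i).
\]

We shall use the following standard deformation principle.
\begin{itemize}
\item[(D)] Let $F_s$, $s\in[0,1]$, be a path of functions on $\cL$ or on $\cL\times S^1$ with $\p_sF_s$ bounded. Suppose that there is no sequence $(s_\nu,y_\nu)$ with $F_{s_\nu}(y_\nu)\to b$ and $\nabla F_{s_\nu}(y_\nu)\to0$. Then $\{(s,y):F_s(y)<b\}$ is a trivial bundle over $[0,1]$.
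\end{itemize}
Indeed, one integrates the field $-(\p_sF_s)\nabla F_s/|\nabla F_s|^2$, which becomes bounded after a cut-off near the level $b$.

\subsection{Invariance, linking and vanishing}

\begin{lemma}[Invariance]\label{lem-inv}
If $K_s\le K_\infty$, $s\in[0,1]$, is a path of $k$-regular Hamiltonians, then $J_k(K_0)=J_k(K_1)$ for all sufficiently large $M$.
\end{lemma}

\begin{proof}
Write $K=K_s$ and $F=F_K$. Given $(\mathbf z,t)$, put $t_0=t$ and $t_{i+1}=R_i(t_i)$, and let $(i)$ denote evaluation at $(z_i,t_i)$. The numbers
\[
\mu_i=\prod_{j=i+1}^{N-1}\big(1+hK_t(j)\big),\qquad -1\le i\le N-1,
\]
are bounded above and bounded away from zero. We have
\begin{gather*}
\p_tF=\mu_{-1}-1,\qquad \p_{p_i}F=\mu_i\big(q_{i+1}-q_i+hK_p(i)\big),\\
\p_{q_i}F=\mu_{i-1}p_{i-1}-\mu_i\big(p_i-hK_q(i)\big).
\end{gather*}
In the last formula for $i=0$, the term $\mu_{i-1}p_{i-1}$ is to be read as $\mu_{N-1}p_{N-1}$. Also, $\p_sF=h\sum\mu_i\,\p_sK(i)$ is bounded.

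A critical point with $F=k$ therefore satisfies $t_N=t_0+k$ and
\begin{gather*}
q_{i+1}-q_i=-hK_p(i),\qquad p_i-p_{i-1}=h\big(K_q(i)+p_{i-1}K_t(i)\big),\\
t_{i+1}-t_i=h\big(K(i)-p_i\cdot K_p(i)\big).
\end{gather*}
This is an Euler scheme for \eqref{eq-flow}, with steps of size $O(h)$. At least one of its points lies in the support of $K$, since otherwise $F=0$. If such critical points existed for arbitrarily large $M$, the Arzel\`a--Ascoli theorem would give a closed trajectory violating the $k$-regularity of some $K_s$. So for large $M$ there are none.

Fix such an $M$, and suppose that $F\to k$ and $\nabla F\to0$ along a sequence. The sequence has no convergent subsequence, so $\mathbf z\to\infty$. The differences $q_{i+1}-q_i$ and $\mu_{i-1}p_{i-1}-\mu_ip_i$ are bounded, and hence every $z_i$ tends to infinity. Eventually all points lie outside the supports, and $\mu_i=1$. Then $z_{i+1}-z_i\to0$, and
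\[
F=\sum_i(p_i-p_0)\cdot(q_{i+1}-q_i)\to0,
\]
a contradiction. Thus (D) applies at the level $k$.

Put $\mathcal X=\{(s,y):y\in X_k(K_s)\}\subset[0,1]\times\cE_k$. By (D) and the parametric version of \eqref{eq-reduce}, each inclusion $\{s\}\times X_k(K_s)\subset\mathcal X$ is a homotopy equivalence. Being $G$-equivariant, it induces an isomorphism in $H_G^*$. Since $\mathcal X\supset[0,1]\times X_k(K_\infty)$, each $J_k(K_s)$ equals the image of $H^*_G([0,1]\times\cE_k,\mathcal X)$ in $H^*_G(\cE_k,X_k(K_\infty))$.
\end{proof}

\begin{lemma}[Linking]\label{lem-link}
Let $K$ be $t$-independent, with $0\le K\le K_\infty$ and $K\ge1$ on $\{|z|\le1\}$. Then $J_1(K)\ne0$ for all $M\ge2$.
\end{lemma}

\begin{proof}
Here $N=M$. Split $\cL=\cL^+\oplus\cL^0\oplus\cL^-$ according to the signs of the eigenvalues of $Q$. These eigenvalues are $\pm\sin(\pi j/M)$, and $\cL^0$ consists of the constant sequences. On $\cL^+$ we thus have $Q\ge2h\sum|z_i|^2$. Since $K\ge1-|z|^2$, it follows that $F_K\ge1$ on $\cL^+$.

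On a sufficiently large sphere $\Sigma\subset\cL^0\oplus\cL^-$ centered at the origin we have $F_{K_\infty}<1$. Indeed, at each point of $\Sigma$ either the $\cL^-$-component is so large that $Q<-\max K_\infty$, or all $z_i$ lie outside the support of $K_\infty$ and $F_{K_\infty}=Q\le0$. Hence
\[
\Sigma\subset\{F_{K_\infty}<1\}\subset\{F_K<1\}\subset\cL\setminus\cL^+ .
\]
The restriction $H^*(\cL,\cL\setminus\cL^+)\to H^*(\cL,\Sigma)$ is a non-zero isomorphism. It factors through the map $H^*(\cL,\{F_K<1\})\to H^*(\cL,\{F_{K_\infty}<1\})$, which is therefore non-zero. Now apply \eqref{eq-reduce} and the K\"unneth formula.
\end{proof}

\begin{lemma}[Vanishing]\label{lem-van}
For every $d>0$ there is $b_0>0$ with the following property. Let $k\ge1$, and let $K$ be a $t$-independent Hamiltonian supported in $\{|z|<d\}$. If $M$ is sufficiently large, then for every $b>0$ the inclusion $\{F_K<b\}\subset\{F_K<b+b_0\}$ of subsets of $\cL$ is null-homotopic.
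\end{lemma}

\begin{proof}
Choose a compactly supported function $g\ge0$ on $\R$ with $g'\ge5d$ on $[-2d,2d]$, and put $b_0=\max g$. Regard $g$ as a function on $\cL$ by evaluating it at the first coordinate of $p_0$. Then
\[
\{F_K<b\}\subset\{F_K+g<b+b_0\}\subset\{F_K<b+b_0\}.
\]
It suffices to show that the middle set is contractible. We join $F_K+g$ to $Q$ by the two paths $F_{sK}+g$ and $Q+sg$, $s\in[0,1]$, and check (D) at the level $b+b_0$.

At a critical point of $F_{sK}+g$ we have
\[
p_i-p_{i-1}=shK_q(z_i),\qquad q_{i+1}-q_i=-shK_p(z_i),
\]
except that $q_1-q_0$ contains an additional term of length $|g'|$. Thus each step of the chain $z_1,\dots,z_N=z_0$ has size $O(h)$, and vanishes unless one of its ends lies in the support of $K$. Suppose that some $z_i$ lies in the support. Then the whole chain lies within $O(h)$ of the support, and so in $\{|z|<2d\}$ for large $M$. This gives $4d>|q_1-q_0|\ge5d-O(h)$, which is impossible.

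So at a critical point all $z_i$ lie outside the support and all $p_i$ coincide. Hence $Q=0$, and the critical value is at most $b_0$. The same conclusion holds for $Q+sg$.

Consider now, for either path, a sequence tending to infinity along which the gradient tends to $0$. The differences $z_{i+1}-z_i$ are bounded, so all $z_i$ leave the support. Then $p_i-p_{i-1}\to0$, and $Q=\sum(p_i-p_0)\cdot(q_{i+1}-q_i)\to0$. The limit values are again at most $b_0$.

By (D), the middle set is diffeomorphic to $\{Q<b+b_0\}$, which is starshaped and hence contractible.
\end{proof}

\subsection{Proof of Theorem \ref{thm-nonsq}}

Write $U=\{H<1\}$, and let $\spec$ be the set of actions of closed characteristics of $\p U$. This set is closed and nowhere dense (a standard consequence of Sard's theorem, cf.\ \cite{HZ}), and $\inf\spec>1$. Assume that $\Phi\in\cG$ takes $\{H\le1\}\times S^1$ into $\{H<r\}\times S^1$ for some $r<1$.

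\step{1} We may assume that $\Phi=\Phi_1$ for a compactly supported contact isotopy $\Phi_s$ starting at the identity. Indeed, take a ball $B\supset\overline U$ such that $\wh B$ contains the support of $\Phi$. Take a compactly supported contact isotopy $\tau_s$ with $\tau_0=\mathrm{id}$ and $\tau_1(\wh B)\cap\wh B=\emptyset$, for instance the lift of a cut-off translation. Then $\Phi_s=\Phi\tau_s\Phi^{-1}\tau_s^{-1}$ starts at the identity, and $\Phi_1=\Phi$ on $\wh B$.

\step{2} Choose $d$ with $\overline U\subset\{|z|<d\}$, take $b_0$ from Lemma \ref{lem-van}, and fix an odd prime $k$ with
\begin{equation}\label{eq-k}
k\,(1/r-1)\ge2b_0 .
\end{equation}
Multiplying $H$ by a constant close to $1$, we keep all the assumptions above and achieve $k\notin\spec$. From now on the coefficient field is $\mathbb F_k$.

Fix a smooth non-increasing function $\chi$ which equals $2$ on $(-\infty,-2]$, vanishes on $[-1,\infty)$, and is convex on the half-line where $\chi\le1$. On this half-line $-\chi'\ge\chi$. For $\sigma\ge4$ and $a>0$ put
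\[
f_\sigma(y)=\sigma\chi(\sigma(y-1)),\qquad K_\sigma=f_\sigma(H),\qquad K_\sigma^a=a\,f_\sigma(H/a).
\]
The Hamiltonian $K_\sigma^a$ is non-negative and non-decreasing in $a$.

Write $f=f_\sigma$. Consider a trajectory of $K^a_\sigma$ on the level $H=ay$ which closes up in time $l$. Its projection to $\R^{2n}$ is either constant, with $f'(y)=0$, or follows a rescaled closed characteristic, with $-lf'(y)\in\spec$. Its projection to $S^1$ has degree $la\,(f-yf')(y)$.

Suppose that $0<f-yf'\le1$ at the point $y$. Then $f\le1$, so $1-2/\sigma<y<1$ and $-f'\ge\sigma f$. It follows that
\[
0<-f'\le\frac1y<\frac1{1-2/\sigma},\qquad f\le\frac2\sigma .
\]
If moreover $f-yf'=1$, then $-f'=(1-f)/y\ge1-2/\sigma$. Recall that $k\notin\spec$ and $\inf\spec>1$. We conclude that for a sufficiently large $\sigma_0$:
\begin{itemize}
\item[(a)] $K_\sigma$ is $k$-regular for all $\sigma\ge\sigma_0$;
\item[(b)] $K_{\sigma_0}^a$ is $1$-regular for all $a\ge1$.
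\end{itemize}

Put $K=K_{\sigma_0}$, and let $(\Phi_s)_*K$ be the Hamiltonian generating the conjugate of the flow of $K$ by $\Phi_s$. These Hamiltonians are $k$-regular. The support of $\Phi_*K$ is a compact subset of $\{H<r\}\times S^1$, while $K_\sigma^r=2r\sigma$ on $\{H\le r(1-2/\sigma)\}$. So there is $\sigma_1\ge\sigma_0$ such that $L=K_{\sigma_1}$ satisfies $\Phi_*K\le L^r$. Choose also $a_1\ge1$ with $K^{a_1}\ge1$ on $\{|z|\le1\}$.

Take $K_\infty$ dominating the three paths
\[
(\Phi_s)_*K,\ s\in[0,1];\qquad K_\sigma,\ \sigma\in[\sigma_0,\sigma_1];\qquad K^a,\ a\in[1,a_1].
\]
Finally, take $M$ so large that Lemma \ref{lem-inv} applies to the first two paths for $k$ and to the third path for $1$, and that Lemma \ref{lem-van} applies to $L$.

\step{3} We claim that $J_k(K)\ne0$. By (b) and Lemmas \ref{lem-inv} and \ref{lem-link}, we have $J_1(K)=J_1(K^{a_1})\ne0$. Since $k$ is prime, the localization theorem \cite[Chapter VII]{Br} says that restriction to the fixed point set,
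\[
H^j_G\big(\cE_k,X_k(K)\big)\to\Big(H^*\big(\cE_1,X_1(K)\big)\otimes H^*(BG)\Big)^j,
\]
is an isomorphism for all large $j$. The same holds for $K_\infty$, and these isomorphisms commute with restriction. As $H^j(BG)\ne0$ for all $j\geq0$, the claim follows.

\step{4} Let $u\in H^2(BG)$ be the Euler class of the standard action of $G$ on the circle. We claim that $J_k(L^r)\subset u\,J_k(L)$.

Let $a<a'$ satisfy $k/a-k/a'\ge b_0$. Note that $F_{L^a}(\sqrt a\,\mathbf z)=aF_L(\mathbf z)$. The maps $\mathbf z\mapsto\sqrt{a/\tau}\,\mathbf z$, $\tau\in[a,a']$, send $\{F_{L^{a'}}<k\}$ into $\{F_{L^a}<k\}$, because
\[
F_{L^a}\big(\sqrt{a/\tau}\,\mathbf z\big)=\frac a\tau F_{L^\tau}(\mathbf z)\le\frac a\tau F_{L^{a'}}(\mathbf z).
\]
For $\tau=a$ this map is the inclusion. For $\tau=a'$ it is identified, by rescaling, with the inclusion $\{F_L<k/a'\}\subset\{F_L<k/a\}$, which is null-homotopic by Lemma \ref{lem-van}. Put $\Pi_a=(\cE_k,X_k(L^a))$. Since $\cL$ is contractible, \eqref{eq-reduce} shows that the map $H^*(\Pi_a)\to H^*(\Pi_{a'})$ vanishes.

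Define $a$ by $2/a=1+1/r$. By \eqref{eq-k}, both maps
\[
H^*(\Pi_r)\to H^*(\Pi_a)\to H^*(\Pi_1)
\]
vanish. For a $G$-pair $\Pi$, the pair $T\Pi=(\Pi\times S^1)/G$ is the mapping torus of a generator of $G$. It fits into the natural Wang and Gysin exact sequences
\[
H^{j-1}(\Pi)\to H^j(T\Pi)\to H^j(\Pi),\qquad
H_G^{j-2}(\Pi)\xrightarrow{\ u\ }H_G^j(\Pi)\to H^j(T\Pi).
\]
By the first sequence, the composition $H^*(T\Pi_r)\to H^*(T\Pi_a)\to H^*(T\Pi_1)$ vanishes. By the second, the image of $H^*_G(\Pi_r)\to H^*_G(\Pi_1)$ lies in $uH_G^*(\Pi_1)$. The claim follows.

\step{5} Combining Lemma \ref{lem-inv}, the inequality $\Phi_*K\le L^r$, Step 4 and (a), we get
\[
J_k(K)=J_k(\Phi_*K)\subset J_k(L^r)\subset u\,J_k(L)=u\,J_k(K).
\]
By Step 3, $J_k(K)$ contains a non-zero homogeneous element. Such an element of minimal degree cannot lie in $u\,J_k(K)$. This contradiction proves the theorem. \qed

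\section{Discussion and further directions}\label{sec-disc}

Together with the theorem of Chiu and Fraser, Theorem \ref{thm-main} decides when a prequantized ball can be squeezed into a prequantized ball, cylinder or polydisc. We have not found the corresponding answer when the source or the target is a general ellipsoid of capacity at least $1$. Nor do we determine, for each pair $R_1,R_2$, the smallest ball inside which $\wh B(R_1)$ can be squeezed into $\wh C(R_2)$.

Convexity enters the proof of Theorem \ref{thm-sq} only through the inclusion $\wh D\subset\{\ell<1\}$. So the same proof applies to any domain which lies on one side of each of the tangent hyperplanes along a closed characteristic of action $1$. It would be interesting to know whether the contact squeezing number of an arbitrary starshaped domain equals its Viterbo capacity \cite{Vi}.

\begin{thebibliography}{99}

\bibitem{AEK} A.~Abbondandolo, O.~Edtmair, J.~Kang, \emph{On closed characteristics of minimal action on a convex three-sphere}, arXiv:2412.01777.

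\bibitem{AM} P.~Albers, W.~J.~Merry, \emph{Orderability, contact non-squeezing, and Rabinowitz Floer homology}, J. Symplectic Geom. 16 (2018), 1481--1547.

\bibitem{Br} G.~E.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Cha} M.~Chaperon, \emph{On generating families}, in: The Floer memorial volume, Birkh\"auser, 1995.

\bibitem{Chiu} S.-F.~Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. 166 (2017), 605--655.

\bibitem{CM} S.~Courte, P.~Massot, \emph{Contactomorphism groups and Legendrian flexibility}, preprint, 2018.

\bibitem{E} Y.~Eliashberg, \emph{New invariants of open symplectic and contact manifolds}, J. Amer. Math. Soc. 4 (1991), 513--520.

\bibitem{EKP} Y.~Eliashberg, S.~S.~Kim, L.~Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. 10 (2006), 1635--1747.

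\bibitem{F} M.~Fraser, \emph{Contact non-squeezing at large scale in $\R^{2n}\times S^1$}, Internat. J. Math. 27 (2016); arXiv:1512.08838.

\bibitem{FSZ} M.~Fraser, S.~Sandon, B.~Zhang, \emph{Contact non-squeezing at large scale via generating functions}, arXiv:2310.11993.

\bibitem{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{GS} V.~L.~Ginzburg, J.~Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. 29 (2018).

\bibitem{HS} J.~Hedicke, E.~Shelukhin, \emph{Non-orderability and the contact Hofer norm}, arXiv:2411.19887.

\bibitem{HZ} H.~Hofer, E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{S} S.~Sandon, \emph{Contact homology, capacity and non-squeezing in $\R^{2n}\times S^1$ via generating functions}, Ann. Inst. Fourier 61 (2011), 145--185.

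\bibitem{U} I.~Uljarevi\'c, \emph{A survey on orderability and contact non-squeezing}, arXiv:2504.12061.

\bibitem{Vi} C.~Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992), 685--710.

\bibitem{Z} B.~Zhang, \emph{Capacities from the Chiu--Tamarkin complex}, arXiv:2103.05143.

\end{thebibliography}

\end{document}
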